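\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{prg}{}[section]
\numberwithin{equation}{section}

\newcommand{\OQ}{\overline{\mathbb Q}}
\newcommand{\x}{{\bf x}}
\newcommand{\g}{{\bf g}}
\newcommand{\jj}{{\bf j}}
\newcommand{\dd}{{\bf d}}
\newcommand{\XX}{{\bf X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\DL}{\Delta_{\mathcal L}}
\newcommand{\HL}{H_{\mathcal L}}
\newcommand{\UU}{\mathcal U}
\newcommand{\kdots}{,\ldots ,}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spn}{span}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[A short proof of the Quantitative Subspace Theorem]
{A short proof of the Quantitative Parametric Subspace Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
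\subjclass[2020]{11J87, 11J68, 11J25}
\keywords{Diophantine approximation, Subspace Theorem, twisted heights}

\begin{document}

\begin{abstract}
Evertse and Ferretti \cite{EF} showed that the parameters for which a twisted
height takes a small value outside one exceptional subspace lie in an
explicitly bounded number of intervals. From this they derived their
quantitative version of the Absolute Parametric Subspace Theorem.

We give a much shorter proof of both results. It applies Roth's Lemma to the
leading part of an auxiliary polynomial on the original space. There is no
passage to an exterior power, no Davenport's Lemma, and no reduction to the
semistable case. The bounds also improve: their dependence on the dimension
becomes polynomial instead of exponential.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

\begin{prg}
Consider a number field $K\subset\OQ$ with set of places $M_K$. For $v\in M_K$
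above the place $p$ of $\mathbb Q$, let $\|\cdot\|_v$ be the absolute value in
$v$ that extends $|\cdot|_p^{[K_v:\mathbb Q_p]/[K:\mathbb Q]}$. Attach to each
$v$ linearly independent linear forms
$L_1^{(v)}\kdots L_n^{(v)}\in K[X_1\kdots X_n]$, drawn from a fixed finite set,
and reals $c_{1v}\kdots c_{nv}$ with sum $0$ which vanish for almost all $v$.
These data define the twisted heights
\begin{equation}\label{twisted}
H_Q(\x):=\prod_{v\in M_K}\max_{1\leq i\leq n}\|L_i^{(v)}(\x)\|_v\,Q^{-c_{iv}}
\qquad(Q\geq 1)
\end{equation}
on $K^n$, and by extension on $\OQ^n$.

The Subspace Theorem of Schmidt \cite{S72} and Schlickewei \cite{Schl} follows
from a statement about these heights, the \emph{Absolute Parametric Subspace
Theorem}. It says that for each $\delta>0$ there are finitely many proper
subspaces of $\OQ^n$ such that, for every large $Q$, one of them contains all
$\x$ with $H_Q(\x)\leq Q^{-\delta}$.
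\end{prg}

\begin{prg}
Bounds for the number of subspaces in the Subspace Theorem begin with Schmidt
\cite{S89}; they were much reduced by Evertse \cite{E96}. For the absolute
parametric theorem, Evertse and Schlickewei \cite{ES} gave a bound which, in
terms of $n$ and $\delta$, has the shape $c^{n^2}\delta^{-n-4}$. Evertse and
Ferretti \cite{EF} brought this down to $c^n\delta^{-3}(\log 2\delta^{-1})^2$,
using ideas of Faltings and W\"ustholz \cite{FW}. Their main theorem,
\cite[Theorem 2.3]{EF}, is an interval result: the points of small twisted height
lie in a single subspace $T$, unless $Q$ belongs to one of a bounded number of
intervals. Stephan \cite{St} has recently extended this to families of weights
$c_{iv}$ by adapting their argument. We know of no essentially different proof.
\end{prg}

\begin{prg}
Here we prove the interval result, and the bound for the number of subspaces,
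in full generality and by a shorter route. The statements are in
Section~\ref{s:results}. The following case of Theorem~\ref{th:sub} is the one
that arises for linear equations in multiplicative groups.

\begin{thm}\label{th:special}
Let $n\geq 2$ and $0<\delta\leq 1$. Suppose that every $L_i^{(v)}$ is one of
$X_1\kdots X_n$, $X_1+\cdots+X_n$, and that $\sum_v\max_ic_{iv}\leq 1$. Then there
is a collection of at most
\[
2\cdot 10^4\,n^8\delta^{-3}\log(6n)\log(n\delta^{-1}\log 6n)
\]
proper subspaces of $\OQ^n$, defined over $K$, such that for each
$Q\geq n^{1/\delta}$ one of them contains
$\{\x\in\OQ^n: H_Q(\x)\leq Q^{-\delta}\}$.
\end{thm}

\noindent
The corresponding bound in \cite{EF} is
$10^62^{2n}n^{10}\delta^{-3}(\log(6n\delta^{-1}))^2$.
\end{prg}

\begin{prg}
Let us explain where the saving comes from. A point of small twisted height
produces a gap between two successive infima of $H_Q$. The vectors below the gap
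span a subspace $W$, and the task is to show that $W$ cannot have large height
for many widely spaced values of $Q$. Roth's Lemma extends to hyperplanes of large
height, but not to subspaces of higher codimension: a conic of small height, for
instance, contains points of arbitrarily large height. For this reason Schmidt
turns $W$ into a hyperplane of an exterior power, with the help of Davenport's
Lemma, and \cite{ES}, \cite{EF} do the same.

We stay in $\OQ^n$. We write equations for $W$ in reduced echelon form and pick a
coefficient $\xi$ of largest height. We then grade the variables so that $\xi$ is
the only such coefficient to survive in the leading parts of the equations. The
leading part of the auxiliary polynomial can now be treated by the ordinary Roth's
Lemma, at the numbers $\xi$. The other variables do no harm, provided the
polynomial has no monomials with unusually distributed exponents, and Siegel's
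Lemma lets us arrange this. This step, Proposition~\ref{pr:nonvan}, is the main
new ingredient.

The second saving is that the outcome, Theorem~\ref{th:gap}, needs no
semistability hypothesis. We apply it twice, first to bound the height of an
exceptional subspace and then to count the intervals. This takes the place of
the filtration, the limit theorem, the height estimate and the quotient
construction of \cite[\S\S15--18]{EF}. Those auxiliary results are not reproved
here.
\end{prg}

\begin{prg}
We quote four results, all of which also underlie \cite{EF}: the absolute
Minkowski theorem of Roy and Thunder, Evertse's version of Roth's Lemma, the
Siegel Lemma of Bombieri and Vaaler, and Hoeffding's inequality. Everything else
is proved below, but several ideas are borrowed.

The overall plan is Schmidt's \cite{S80}. So are the index conditions in
Proposition~\ref{pr:aux}\,(i) and, for hyperplanes, the reduction to two variables
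per block. Condition (ii) of that proposition, with weights changing from block
to block and counted by Hoeffding's inequality, is modelled on
\cite[\S13]{EF}, which builds on \cite{FW}. The gap principle and the
Liouville-type argument in Lemma~\ref{le:basic}\,(i) follow \cite{ES}, \cite{EF}.
The weight of a subspace and its supermodularity come from \cite{FW}, \cite{EF}.
Lemma~\ref{le:compare} is a version for fixed $Q$ of the link between weights and
successive infima found in \cite[\S16]{EF}; see also \cite{BS}.
\end{prg}

\begin{prg}
Section~\ref{s:results} states the results, and Section~\ref{s:deduce} reduces
them to Theorem~\ref{th:main}. Sections~\ref{s:notation} and~\ref{s:geom} contain
some estimates for heights and the statement of Theorem~\ref{th:gap}, whose proof
occupies Sections~\ref{s:nonvan}--\ref{s:proofgap}. Theorem~\ref{th:main} is
derived in Section~\ref{s:proofmain}.
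\end{prg}

\section{Statement of the results}\label{s:results}

\begin{prg}
Throughout the paper we make the same assumptions as in \cite[\S2]{EF}:
\begin{gather}
n\geq 2,\qquad 0<\delta\leq 1,\label{hyp1}\\
L_1^{(v)}\kdots L_n^{(v)}\in K[X_1\kdots X_n]\text{ are independent linear forms }
(v\in M_K),\label{hyp2}\\
\bigcup_{v\in M_K}\{L_1^{(v)}\kdots L_n^{(v)}\}=\{L_1\kdots L_r\}
\quad\text{with } r\leq R,\label{hyp3}\\
c_{1v}=\cdots=c_{nv}=0\quad\text{for all but finitely many }v,\label{hyp4}\\
\sum_{i=1}^nc_{iv}=0\quad(v\in M_K),\qquad
\sum_{v\in M_K}\max_i c_{iv}\leq 1.\label{hyp5}
\end{gather}
In particular $R\geq n$. Set
\[
\DL:=\prod_{v}\|\det(L_1^{(v)}\kdots L_n^{(v)})\|_v,\qquad
\HL:=\prod_{v}\max_{i_1<\cdots<i_n}\|\det(L_{i_1}\kdots L_{i_n})\|_v .
\]
If $E$ is a finite extension of $K$ and $u$ is a place of $E$ above $v$, we take
$L_i^{(u)}:=L_i^{(v)}$ and $c_{iu}:=c_{iv}[E_u:K_v]/[E:K]$. Formula
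\eqref{twisted} over $E$ then extends $H_Q$ to $E^n$, and so $H_Q$ is defined on
$\OQ^n$. We write
\[
\Sigma(Q):=\{\x\in\OQ^n:\ H_Q(\x)\leq\DL^{1/n}Q^{-\delta}\},\qquad
C_0:=\max(\HL^{1/R},n^{1/\delta}).
\]

\begin{thm}\label{th:sub}
There is a collection of at most
\[
2\cdot 10^4\,n^8\delta^{-3}\log(3R)\log(n\delta^{-1}\log 3R)
\]
proper subspaces of $\OQ^n$, defined over $K$, such that for each $Q\geq C_0$ one
of them contains $\Sigma(Q)$.
\end{thm}

This implies \cite[Theorem 2.1]{EF}, which has the larger bound
\[
10^62^{2n}n^{10}\delta^{-3}\log(3\delta^{-1}R)\log(\delta^{-1}\log 3R).
\]
Theorem~\ref{th:special} follows on taking $R=2n$, since there $\DL=\HL=1$.
\end{prg}

\begin{prg}
Let $U$ be a subspace of $\OQ^n$. Its \emph{weight} is
\[
w(U):=\sum_{v\in M_K}w_v(U),\qquad w_v(U):=\min_I\sum_{i\in I}c_{iv},
\]
where $I$ runs through the subsets of $\{1\kdots n\}$ for which the restrictions
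of the $L_i^{(v)}$ $(i\in I)$ form a basis of the dual of $U$. The function $w$
takes finitely many values, and $w(\{{\bf 0}\})=w(\OQ^n)=0$. Let $T$ be a proper
subspace, of least possible dimension, such that
\begin{equation}\label{defT}
\frac{w(T)}{n-\dim T}\geq\frac{w(U)}{n-\dim U}
\quad\text{for all proper subspaces $U$ of $\OQ^n$.}
\end{equation}
This is the exceptional subspace of \cite{EF}. It is known to be unique and
defined over $K$, but we shall use neither fact.

\begin{thm}\label{th:int}
Let $m_0$ be an integer with
\[
m_0\geq\big[10^4\,n^9\delta^{-2}\log 3R\big],\qquad\text{and let}\quad
\omega_0:=\delta^{-1}\log 3R .
\]
There are reals $C_0\leq Q_1<\cdots<Q_{m_0}$ such that every $Q\geq 1$ with
$\Sigma(Q)\not\subseteq T$ belongs to
\[
[1,C_0)\cup[Q_1,Q_1^{\omega_0})\cup\cdots\cup[Q_{m_0},Q_{m_0}^{\omega_0}).
\]
\end{thm}

The choice $m_0=[10^52^{2n}n^{10}\delta^{-2}\log(3\delta^{-1}R)]$ gives exactly
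\cite[Theorem 2.3]{EF}.
\end{prg}

\begin{prg}
Both theorems are consequences of the following variant, which has fewer but
longer intervals.

\begin{thm}\label{th:main}
Put
\begin{equation}\label{defm}
m:=\lceil 50\,n^8\delta^{-2}\log 3R\rceil,\qquad \omega:=m^3 .
\end{equation}
At most $5m$ of the intervals $[C_0^{\omega^i},C_0^{\omega^{i+1}})$
$(i=0,1,2,\ldots)$ contain a real $Q$ with $\Sigma(Q)\not\subseteq T$.
\end{thm}
\end{prg}

\section{Deduction of Theorems \ref{th:sub} and \ref{th:int}}\label{s:deduce}

The group ${\rm Gal}(\OQ/K)$ permutes the places above each $v\in M_K$, so it
preserves $H_Q$ and $\Sigma(Q)$. Hence the span of any union of sets $\Sigma(Q)$ is
defined over $K$. We need the usual gap principle.

\begin{lemma}\label{le:gapprinciple}
If $B\geq n^{1/\delta}$, then the sets $\Sigma(Q)$ with $B\leq Q<B^{1+\delta/2}$
together span a proper subspace of $\OQ^n$.
\end{lemma}

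\begin{proof}
For $\x$ in one of these sets, \eqref{hyp5} gives
\[
H_B(\x)\leq (Q/B)H_Q(\x)<\DL^{1/n}B^{-\delta/2}\leq n^{-1/2}\DL^{1/n}.
\]
But if $\x_1\kdots\x_n$ are linearly independent, then the product formula,
Hadamard's inequality and $\sum_ic_{iv}=0$ give
$\DL\leq n^{n/2}H_B(\x_1)\cdots H_B(\x_n)$.
\end{proof}

Assume Theorem~\ref{th:main}. As $\omega_0\geq\log 3R\geq\log 6$, we have
\[
m\leq 51\,n^8\delta^{-2}\log 3R\leq 29\,n^8\omega_0^2\leq(n\omega_0)^8,
\qquad\text{so}\quad \log\omega\leq 24\log(n\omega_0).
\]

\begin{proof}[Proof of Theorem \ref{th:int}]
Each interval in Theorem~\ref{th:main} is covered by
\[
\lceil\log\omega/\log\omega_0\rceil\leq 25+42\log n\leq 30n
\]
intervals $[B,B^{\omega_0})$ with $B\geq C_0$. In total we need at most
$150nm\leq m_0$ of these, and we add arbitrary ones to reach $m_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:sub}]
Since $\log(1+\delta/2)\geq 0.4\,\delta$, each interval in Theorem~\ref{th:main}
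is covered by at most $61\delta^{-1}\log(n\omega_0)$ intervals
$[B,B^{1+\delta/2})$ with $B\geq C_0$. Each of the latter contributes one subspace,
by Lemma~\ref{le:gapprinciple}. The sets $\Sigma(Q)$ contained in $T$ span one
more. The total is at most $1+305\,m\delta^{-1}\log(n\omega_0)$, which is below
the stated bound.
\end{proof}

\section{Notation and elementary estimates}\label{s:notation}

\begin{prg} {\bf Conventions.}
Replacing $K$ by a finite extension preserves \eqref{hyp1}--\eqref{hyp5} and
changes none of $H_Q$, $\DL$, $\HL$, $w$. So whenever finitely many vectors are
under consideration, we may suppose that their coordinates lie in $K$.

Let $s(v):=[K_v:\mathbb R]/[K:\mathbb Q]$ for infinite $v$, and $s(v):=0$ for
finite $v$. Then $\sum_vs(v)=1$ and
$\|a_1+\cdots+a_t\|_v\leq t^{s(v)}\max_i\|a_i\|_v$. For a non-zero vector
${\bf a}$ put $h({\bf a}):=\sum_v\log\max_i\|a_i\|_v$. Define
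$h_2({\bf a})\geq h({\bf a})$ in the same way, but using at each infinite place the
Euclidean norm raised to the power $s(v)$. The height of a polynomial is that of
its coefficient vector, and $h(\xi):=h(1,\xi)$ for $\xi\in\OQ$.

After a linear change of variables over $K$, which does not affect
Theorem~\ref{th:main}, we assume that $X_1\kdots X_n$ are among $L_1\kdots L_r$.
Every non-zero minor of the coefficient matrix of $L_1\kdots L_r$ is then, up to
sign, a minor of order $n$. Thus, if $\beta_v$ denotes the largest value of
$\|\cdot\|_v$ on the minors of all orders,
\begin{equation}\label{beta}
\beta_v\geq 1,\qquad\prod_v\beta_v=\HL .
\end{equation}

Besides $m$ and $\omega$ from \eqref{defm}, we use the parameters
\[
b:=R^n(n+\log\HL),\qquad \gamma:=\frac{\delta}{n(n+1)},\qquad
\eps:=\frac{\delta}{10n^4}.
\]
They satisfy
\begin{equation}\label{params}
b\geq n^3+4\log\HL,\qquad \gamma>6n^2\eps,\qquad
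e^{2m\eps^2}\geq 3R,\qquad m\geq 100/\eps .
\end{equation}
\end{prg}

\begin{prg} {\bf Heights of subspaces.}
We work with $q=\log Q$ and write $h_q(\x):=\log H_{e^q}(\x)$ for $\x\neq{\bf 0}$.
Let $U$ be a subspace with basis $\x_1\kdots\x_k$. Its height $h(U)$ is the height
of the vector of $k\times k$ minors of the matrix $(\x_1\kdots\x_k)$. Its twisted
height is
\begin{equation}\label{hqU}
h_q(U):=\sum_v\max_{\#I=k}
\Big(\log\big\|\det\big(L_i^{(v)}(\x_j)\big)_{i\in I,\,j\leq k}\big\|_v
-q\sum_{i\in I}c_{iv}\Big).
\end{equation}
Neither depends on the basis, and both are $0$ for $U=\{{\bf 0}\}$. Note that
$h_q(\OQ\x)=h_q(\x)$, $h(\OQ^n)=0$ and $h_q(\OQ^n)=\log\DL$.

\begin{lemma}\label{le:basic}
Let $q\geq 0$ and let $U$ be a subspace of $\OQ^n$.
\begin{itemize}
\item[(i)] $|h_q(U)+qw(U)|\leq R^nh(U)+b$. In particular, $|\log\DL|\leq b$.
\item[(ii)] $h_q(U+\OQ\x)\leq h_q(U)+h_q(\x)+\log n$ for $\x\notin U$.
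\item[(iii)] $h_q(\x)\geq -q-2b$ for $\x\neq{\bf 0}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We may assume $k>0$. Let ${\bf a}=(a_1\kdots a_t)$ list the non-zero
$k\times k$ minors of the $r\times k$ matrix $(L_i(\x_j))$, so that $t\leq R^n$. By
the Cauchy--Binet formula and \eqref{beta},
$h({\bf a})\leq h(U)+\log\HL+n$. If we add $qw_v(U)$ to the term of \eqref{hqU} at
$v$, the result lies between $\log\min_i\|a_i\|_v$ and $\log\max_i\|a_i\|_v$. The
upper bounds sum to $h({\bf a})$. The lower bounds sum to at least
$-(t-1)h({\bf a})$, by the product formula for $a_1\cdots a_t$.

(ii) Expand each determinant along the column belonging to $\x$.

(iii) Complete $\x$ to a basis by $n-1$ unit vectors. Each of these has
$h_0\leq\log\HL$, so (ii) gives
$-b\leq\log\DL\leq h_0(\x)+(n-1)\log(n\HL)\leq h_0(\x)+b$. Finally,
$h_q(\x)\geq h_0(\x)-q$ by \eqref{hyp5}.
\end{proof}
\end{prg}

\section{Geometry of numbers and gap spaces}\label{s:geom}

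The absolute Minkowski theorem of Roy and Thunder \cite{RT}, in the form given in
\cite[Corollary 7.2]{ES}, says that the product of the $n$ successive infima of
$H_Q$ on $\OQ^n$ is at most $2^{n(n-1)/2}\DL$. Here the $i$-th infimum is that of
the reals $\lambda$ for which $H_Q(\x)\leq\lambda$ has $i$ linearly independent
solutions. Consequently, for each $q>0$ there is a basis $\g_1\kdots\g_n$ of
$\OQ^n$ such that the numbers $\lambda_i:=h_q(\g_i)/q$ satisfy
\begin{equation}\label{mink}
\lambda_1\leq\cdots\leq\lambda_n,\qquad
q(\lambda_1+\cdots+\lambda_n)\leq\log\DL+n^2 .
\end{equation}
We call it a \emph{reduced basis for $q$}, with \emph{exponents} $\lambda_i$.

\begin{lemma}\label{le:reduced}
Let $q\geq\omega b$, and let $\g_1\kdots\g_n$ be a reduced basis for $q$.
\begin{itemize}
\item[(i)] $\lambda_1+\cdots+\lambda_n\leq\eps$ and $\lambda_n-\lambda_1\leq n+1$.
\item[(ii)] If $U$ is a complement of $\spn\{\g_i:i\notin I\}$ in $\OQ^n$, then
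$h_q(U)\geq q\sum_{i\in I}\lambda_i-b$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The sum is at most $2b/q\leq\eps$, and $\lambda_1\geq-1-\eps$ by
Lemma~\ref{le:basic}\,(iii). Hence
$\lambda_n-\lambda_1\leq\sum_i(\lambda_i-\lambda_1)\leq\eps+n(1+\eps)\leq n+1$.

(ii) Lemma~\ref{le:basic}\,(ii) gives
$\log\DL\leq h_q(U)+q\sum_{i\notin I}\lambda_i+n\log n$. Combine this with
\eqref{mink} and $n^2+n\log n\leq b$.
\end{proof}

A \emph{gap space for $q$} is a subspace $\spn\{\g_1\kdots\g_k\}$, where
$\g_1\kdots\g_n$ is a reduced basis for $q$, $0<k<n$, and
$\lambda_{k+1}-\lambda_k\geq\gamma$. The next three sections prove the following.

\begin{thm}\label{th:gap}
Let $q_1\geq\omega b$ and $q_{l+1}\geq\omega q_l$ for $l=1\kdots m-1$. For
$l=1\kdots m$, let $W_l$ be a gap space for $q_l$. Then for at least one $l$,
\[
h(W_l)<\omega^{m+1}b\,q_l/q_1 .
\]
\end{thm}

\section{A non-vanishing result for subspaces of any dimension}\label{s:nonvan}

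Let $\dd=(d_1\kdots d_m)$ be a tuple of positive integers, and put
$d:=d_1+\cdots+d_m$. We use Evertse's version of Roth's Lemma
\cite[Theorem 3]{E95}, written in affine coordinates. It is valid for any
$m\geq 2$ and $0<\eps\leq 1$.

\begin{lemma}[Roth's Lemma]\label{le:roth}
Suppose that
\begin{equation}\label{ratio}
d_l/d_{l+1}\geq 2m^2/\eps\qquad(l=1\kdots m-1).
\end{equation}
Let $F\in\OQ[x_1\kdots x_m]$ be non-zero, of degree at most $d_l$ in $x_l$, and let
$\xi_1\kdots\xi_m\in\OQ$ satisfy
\[
d_l\,h(\xi_l)>(3m^2/\eps)^m\big(d+h_2(F)\big)\qquad(l=1\kdots m).
\]
Then the Taylor expansion of $F$ at $(\xi_1\kdots\xi_m)$ contains a monomial
$\prod_l(x_l-\xi_l)^{e_l}$ with $\sum_le_l/d_l<m\eps$.
\end{lemma}

We prepare its use with some linear algebra. Given $k$ with $0<k<n$, assign to
$X_1\kdots X_n$ the \emph{levels}
\[
1,\ 2,\ \ldots,\ k,\ k,\ k+1,\ \ldots,\ n-1 ,
\]
so that only $X_k$ and $X_{k+1}$ share a level. The level of a monomial is the sum
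of the levels of its factors. The \emph{leading part} of a polynomial is the sum
of its terms of highest level.

\begin{lemma}\label{le:echelon}
Let $Y_1\kdots Y_n$ be linearly independent linear forms in $X_1\kdots X_n$ over
$\OQ$, let $0<k<n$, and let $W$ be the subspace $Y_{k+1}=\cdots=Y_n=0$. After
renumbering the variables, there are $\xi\in\OQ$, linear forms $Y_1'\kdots Y_n'$
and a permutation $\pi$ of $\{1\kdots n\}$ with $\pi(k)\leq k<\pi(k+1)$, such that
\begin{itemize}
\item[(i)] $h(\xi)\geq n^{-2}h(W)-1$;
\item[(ii)] $Y_i'$ has leading part $Z_i$, where $Z_{k+1}:=X_{k+1}-\xi X_k$ and
$Z_i:=X_i$ for $i\neq k+1$;
\item[(iii)] each $Y_t$ is a linear combination of the $Y_i'$ with $\pi(i)\geq t$.
\end{itemize}
\end{lemma}

\begin{proof}
Number the variables so that $\spn\{Y_{k+1}\kdots Y_n\}$ has a basis
\[
B_i=X_i-\sum_{j\leq k}\xi_{ij}X_j\qquad(i=k+1\kdots n),
\]
and so that $\xi:=\xi_{k+1,k}$ has the largest height among the $\xi_{ij}$. For a
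suitable basis of $W$, the minors defining $h(W)$ are, up to sign, $1$ and the minors
of $(\xi_{ij})$. Hence $h(W)\leq\sum_{i,j}h(\xi_{ij})+\log n!$, which gives (i).

Put $B_i:=X_i$ for $i\leq k$. Then $B_1\kdots B_n$ is a basis of the linear forms,
and $B_i$ has leading part $Z_i$ for every $i$. Define the \emph{pivot} of a non-zero
form as the largest $i$ for which $B_i$ occurs in it.

We now modify $Y_n,Y_{n-1}\kdots Y_1$ in turn, by adding multiples of forms with
larger index and by rescaling. This changes none of the spaces
$\spn\{Y_t\kdots Y_n\}$. First we bring $Y_1\kdots Y_k$ into
$\spn\{B_1\kdots B_k\}$. Then, by Gaussian elimination within each of the two groups
$t\leq k$ and $t>k$, we make the pivots distinct, with coefficient $1$. Let $Y_i'$ be
the resulting form with pivot $i$, and let $\pi(i)$ be its position in the list.
Then $\pi$ preserves both groups, and (iii) holds. Within each group the level of
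$Z_i$ increases strictly with $i$, and this gives (ii).
\end{proof}

From now on we consider polynomials in $m$ blocks $\XX_l=(X_{l1}\kdots X_{ln})$. We
say that $P$ has \emph{degree} $\dd$ if it is homogeneous of degree $d_l$ in $\XX_l$
for each $l$. Let $\UU$ be the set of tuples $\jj=(j_{li})$ of non-negative integers
with $\sum_ij_{li}=d_l$ for each $l$. For a tuple of reals $\tau=(\tau_{li})$ put
\[
\langle\tau,\jj\rangle:=\sum_{l=1}^m\sum_{i=1}^n\tau_{li}\,j_{li}/d_l .
\]
A \emph{coordinate system} $Y=(Y_{li})$ consists of a basis $Y_{l1}\kdots Y_{ln}$ of
the linear forms in $\XX_l$, for each $l$. A polynomial $P$ of degree $\dd$ is a
unique linear combination of the monomials $Y^{\jj}=\prod_{l,i}Y_{li}^{j_{li}}$
$(\jj\in\UU)$. We write $\supp_YP$ for the set of those $\jj$ that occur.

\begin{prop}\label{pr:nonvan}
Let $Y$ be a coordinate system. For $l=1\kdots m$ let $0<k_l<n$, let $W_l$ be the
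subspace $Y_{l,k_l+1}=\cdots=Y_{ln}=0$, and let $\lambda_{li}$ be reals with
\[
\lambda_{l1}\leq\cdots\leq\lambda_{ln}\leq\lambda_{l1}+n+1,\qquad
\lambda_{l,k_l+1}-\lambda_{l,k_l}\geq\gamma .
\]
Then there are reals $\nu_{li}$ with
\begin{equation}\label{nu}
\lambda_{l1}\leq\nu_{li}\leq\lambda_{ln},\qquad
\sum_{i}\nu_{li}\leq\sum_i\lambda_{li}-\gamma\qquad(l=1\kdots m)
\end{equation}
which have the following property. For every $\dd$ with \eqref{ratio}, and every
non-zero $P$ of degree $\dd$ such that
\begin{equation}\label{large}
d_l\big(n^{-2}h(W_l)-1\big)>(3m^2/\eps)^m\big(d+h_2(P)\big)\qquad(l=1\kdots m),
\end{equation}
we have
\begin{equation}\label{key}
\min_{\jj\in\supp_YP}\langle\lambda,\jj\rangle\ \leq\
\max_{\jj\in\supp_XP}\langle\nu,\jj\rangle+(n+1)m\eps .
\end{equation}
\end{prop}

\begin{proof}
We are free to renumber the variables within each block. Applying
Lemma~\ref{le:echelon} to each block, we obtain numbers $\xi_l$, permutations
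$\pi_l$, levels for all variables, and coordinate systems $Y'$ and $Z$. Put
\[
\mu_{li}:=\lambda_{l,\pi_l(i)},\qquad
\nu_{li}:=\mu_{li}\ \ (i\neq k_l+1),\qquad \nu_{l,k_l+1}:=\mu_{l,k_l}.
\]
Since $\pi_l(k_l)\leq k_l<\pi_l(k_l+1)$, we have
\begin{equation}\label{drop}
\gamma\leq\mu_{l,k_l+1}-\nu_{l,k_l+1}\leq n+1 ,
\end{equation}
and \eqref{nu} follows.

Let $\sigma$ be the left-hand side of \eqref{key}. By
Lemma~\ref{le:echelon}\,(iii), $Y_{lt}$ is a combination of forms $Y'_{li}$ with
$\mu_{li}\geq\lambda_{lt}$. Therefore
\begin{equation}\label{sigma}
\langle\mu,\jj\rangle\geq\sigma\qquad\text{for all }\jj\in\supp_{Y'}P .
\end{equation}

Let $\overline P$ be the leading part of $P$. The leading part of $(Y')^{\jj}$ is
$Z^{\jj}$, and the $Z^{\jj}$ are linearly independent. So we obtain $\overline P$
from the expansion of $P$ in the coordinates $Y'$ by replacing each $(Y')^{\jj}$ by
$Z^{\jj}$ and keeping the terms of highest level. Thus
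\begin{equation}\label{supports}
\supp_Z\overline P\subseteq\supp_{Y'}P,\qquad
\supp_X\overline P\subseteq\supp_XP .
\end{equation}

Regard $\overline P$ as a polynomial in the variables $X_{li}=Z_{li}$ with
$i\neq k_l,k_l+1$, and choose a monomial $M$ in these variables whose coefficient
$G$ is non-zero. Then $G$ is a polynomial in the pairs $(X_{l,k_l},X_{l,k_l+1})$,
homogeneous of degree at most $d_l$ in the $l$-th pair. Put
\[
F(x_1\kdots x_m):=G(1,x_1;\ldots;1,x_m).
\]
The coefficients of $F$ form a subfamily of those of $P$, so $h_2(F)\leq h_2(P)$. By
\eqref{large} and Lemma~\ref{le:echelon}\,(i), Roth's Lemma applies to $F$ at
$(\xi_1\kdots\xi_m)$. Our substitution turns $Z_{l,k_l}$ into $1$ and $Z_{l,k_l+1}$
into $x_l-\xi_l$. Hence there is
\[
\jj\in\supp_Z(MG)\subseteq\supp_Z\overline P\qquad\text{with}\quad
\sum_lj_{l,k_l+1}/d_l<m\eps .
\]

Take any $\jj'\in\supp_X(MG)\subseteq\supp_X\overline P$. The tuples $\jj$ and
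$\jj'$ both lie in $\UU$, and $j_{li}=j'_{li}$ for $i\neq k_l,k_l+1$. As
$\nu_{l,k_l}=\nu_{l,k_l+1}$, it follows that
$\langle\nu,\jj\rangle=\langle\nu,\jj'\rangle$. By
\eqref{drop}--\eqref{supports} we conclude that $\jj'\in\supp_XP$ and
\[
\sigma\leq\langle\mu,\jj\rangle
\leq\langle\nu,\jj\rangle+(n+1)m\eps=\langle\nu,\jj'\rangle+(n+1)m\eps .
\qedhere
\]
\end{proof}

\section{The auxiliary polynomial}\label{s:aux}

Put $N:=\#\UU$, so that $N\leq n^d$. We need two standard tools.

The first is Siegel's Lemma, in a form which follows from Bombieri and Vaaler
\cite[Theorem 9]{BV}. \emph{There is $c_K\geq 0$, depending only on $K$, such that
any set of at most $N/2$ non-zero linear forms over $K$ in $N$ variables, each with
$h_2\leq\eta$ (where $\eta\geq 0$), has a common zero
${\bf a}\in K^N\setminus\{{\bf 0}\}$ with}
\[
h_2({\bf a})\leq\eta+\tfrac12\log N+c_K .
\]

The second is Hoeffding's inequality \cite[Theorem 2]{H}. \emph{A sum of $m$
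independent random variables, each with values in an interval of length $\rho>0$,
exceeds its mean by $\rho m\eps$ or more with probability at most $e^{-2m\eps^2}$.}

If $\jj$ is uniformly distributed on $\UU$, then its $m$ blocks are independent, and
$j_{li}/d_l$ has mean $1/n$. So if for each $l$ the reals
$\tau_{l1}\kdots\tau_{ln}$ lie in an interval of length $\rho$, then by
\eqref{params}
\begin{equation}\label{count}
\#\Big\{\jj\in\UU:\ \langle\tau,\jj\rangle>\frac1n\sum_{l,i}\tau_{li}+\rho m\eps\Big\}
\leq\frac N{3R}.
\end{equation}

For $P$ of degree $\dd$ and $v\in M_K$ we write
\begin{equation}\label{expansion}
P=\sum_{\jj\in\UU}a^{(v)}_{\jj}\prod_{l,i}L_i^{(v)}(\XX_l)^{j_{li}},\qquad
A_v:=\max_{\jj}\|a^{(v)}_{\jj}\|_v .
\end{equation}

\begin{prop}\label{pr:aux}
Suppose that $d\geq c_K$, and that for each $l$ the reals $\nu_{l1}\kdots\nu_{ln}$
lie in an interval of length $n+1$. Then there is a non-zero polynomial $P$ over $K$
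of degree $\dd$ such that
\begin{itemize}
\item[(i)] whenever $a_{\jj}^{(v)}\neq 0$, we have
$\sum_lj_{li}/d_l\geq m/n-m\eps$ for $i=1\kdots n$;
\item[(ii)] $\langle\nu,\jj\rangle\leq\frac1n\sum_{l,i}\nu_{li}+(n+1)m\eps$ for all
$\jj\in\supp_XP$;
\item[(iii)] $d+h_2(P)\leq bd$ and $\sum_v\log A_v\leq 2bd$.
\end{itemize}
\end{prop}

\begin{proof}
For fixed $v$ and $i$, condition (i) says that $P$ lies in the ideal generated by the
products $\prod_lL_i^{(v)}(\XX_l)^{e_l}$ with $\sum_le_l/d_l\geq m/n-m\eps$. This
depends only on the form $L_i^{(v)}$, so it suffices to impose it for $r\leq R$ pairs
$(v,i)$. For each pair it requires the vanishing of at most $N/(3R)$ of the
$a_{\jj}^{(v)}$; this is \eqref{count} with $\tau_{li}=-1$ for all $l$ and the other
entries $0$. Likewise, (ii) requires the vanishing of at most $N/(3R)$ coefficients of
$P$. Altogether we have at most $(R+1)N/(3R)\leq N/2$ linear equations in the $N$
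coefficients of $P$.

Let $\Delta_v:=\det(L_1^{(v)}\kdots L_n^{(v)})$. By Cramer's rule, $\Delta_vX_i$ is a
combination of $L_1^{(v)}\kdots L_n^{(v)}$ whose coefficients are, up to sign, among
the minors in \eqref{beta}. Hence $\Delta_v^da_{\jj}^{(v)}$ is a non-zero linear form
in the coefficients of $P$, and at each place $u$ of $K$ the coefficients of this form
have absolute value at most $(n^{s(u)}\beta_u)^d$. So all our equations have
$h_2\leq\frac12\log N+d\log(n\HL)$. Siegel's Lemma gives a solution $P\neq 0$ with
\[
h_2(P)\leq d\log(n^2\HL)+d .
\]
The same estimate with $u=v$ yields
\[
\sum_v\log A_v\leq\log N+h(P)+d\log(n\HL/\DL)\leq d\log(n^4\HL^2/\DL)+d .
\]
Now (iii) follows from \eqref{params} and $|\log\DL|\leq b$.
\end{proof}

\section{Proof of Theorem \ref{th:gap}}\label{s:proofgap}

Suppose, on the contrary, that
\begin{equation}\label{contrary}
h(W_l)\geq\omega^{m+1}b\,q_l/q_1\qquad(l=1\kdots m).
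\end{equation}
Let $\g_{l1}\kdots\g_{ln}$ be a reduced basis for $q_l$ which exhibits $W_l$ as a gap
space, and let $\lambda_{l1}\kdots\lambda_{ln}$ be its exponents. Enlarge $K$ so that
all $\g_{lt}$ lie in $K^n$. Let $Y$ be the dual coordinate system, given by
$\XX_l=\sum_tY_{lt}\g_{lt}$. By Lemma~\ref{le:reduced}\,(i),
Proposition~\ref{pr:nonvan} applies with $k_l=\dim W_l$, and it provides reals
$\nu_{li}$.

Let $D$ be a large real and put $d_l:=\lceil D/q_l\rceil$. Constants implied by
$O(\cdot)$ may depend on everything chosen so far, but not on $D$, on $v$, or on
elements of $\UU$. Thus
\begin{equation}\label{round}
q_lj_{li}=Dj_{li}/d_l+O(1)\qquad(\jj\in\UU).
\end{equation}
As $q_{l+1}/q_l\geq\omega>3m^2/\eps$, for large $D$ we have \eqref{ratio} and
$c_K\leq d\leq 2D/q_1$. Let $P$ be the polynomial from Proposition~\ref{pr:aux}. By
\eqref{contrary} and $\omega>3n^2$,
\[
d_l\big(n^{-2}h(W_l)-1\big)>2\omega^mbD/q_1\geq\omega^mbd
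\geq(3m^2/\eps)^m\big(d+h_2(P)\big),
\]
which is \eqref{large}. So \eqref{key} holds. Combining it with
Proposition~\ref{pr:aux}\,(ii), \eqref{nu} and $\sum_i\lambda_{li}\leq\eps$, we find
$\jj\in\supp_YP$ with
\begin{equation}\label{upper}
\langle\lambda,\jj\rangle\leq\frac mn(\eps-\gamma)+2(n+1)m\eps .
\end{equation}

Let $p\in K^*$ be the coefficient of $Y^{\jj}$ in $P$. We estimate it at a place $v$.
Put
\[
G_{ltv}:=\max_i\|L_i^{(v)}(\g_{lt})\|_v\,e^{-q_lc_{iv}},\qquad\text{so that}\quad
\sum_v\log G_{ltv}=q_l\lambda_{lt}.
\]
Substitute $L_i^{(v)}(\XX_l)=\sum_tL_i^{(v)}(\g_{lt})Y_{lt}$ in \eqref{expansion}.
This expresses $p$ as a sum of at most $Nn^d\leq n^{2d}$ terms. Each term comes from
some $\jj'$ with $a_{\jj'}^{(v)}\neq0$, and has absolute value at most
\[
A_v\cdot\exp\Big(\sum_{l,i}q_lc_{iv}j'_{li}\Big)\cdot\prod_{l,t}G_{ltv}^{j_{lt}} .
\]
By Proposition~\ref{pr:aux}\,(i), the $n$ numbers
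$z_i:=\sum_lj'_{li}/d_l-m/n+m\eps$ are non-negative, and their sum is $nm\eps$. Using
\eqref{round} and $\sum_ic_{iv}=0$, we get
\[
\sum_{l,i}q_lc_{iv}j'_{li}=D\sum_ic_{iv}z_i+O\big(\max_ic_{iv}\big)
\leq\big(Dnm\eps+O(1)\big)\max_ic_{iv}.
\]
Now take logarithms and sum over $v$. The product formula, \eqref{hyp5},
Proposition~\ref{pr:aux}\,(iii) and \eqref{round} give
\[
0=\sum_v\log\|p\|_v\leq 2d\log n+2bd+Dnm\eps+D\langle\lambda,\jj\rangle+O(1).
\]
Here $2d\log n+2bd\leq 3bd\leq 6D/\omega$, and $6/\omega<m\eps$. Hence for large $D$,
\[
\langle\lambda,\jj\rangle\geq-(n+1)m\eps .
\]
Together with \eqref{upper} this gives $\gamma\leq(3n^2+3n+1)\eps<5n^2\eps$, which
contradicts \eqref{params}. Theorem~\ref{th:gap} is proved.\qed

\section{Proof of Theorem \ref{th:main}}\label{s:proofmain}

For $\theta>0$ consider the maximum of $w(U)-\theta\dim U$ over all subspaces $U$ of
$\OQ^n$. It is non-negative, so it is not attained at $U=\OQ^n$. As a function of
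$\theta$ it is therefore convex and piecewise linear, with slopes in
$\{0,-1\kdots-(n-1)\}$. Hence there are an open interval $J\subseteq(0,\delta)$ of
length $\delta/n=(n+1)\gamma$ and a subspace $T_0$ such that
\begin{equation}\label{defT0}
w(T_0)-\theta\dim T_0\geq w(U)-\theta\dim U\qquad
\text{for all $U$ and all $\theta\in J$.}
\end{equation}
We shall prove the theorem with $T_0$ in place of $T$. The next lemma shows that this
is enough.

\begin{lemma}\label{le:inclusion}
We have $T_0\subseteq T$.
\end{lemma}

\begin{proof}
Fix $v$, order the indices so that $c_{1v}\leq\cdots\leq c_{nv}$, and let $V_i$ be the
subspace $L_1^{(v)}=\cdots=L_i^{(v)}=0$. A set $I$ as in the definition of $w_v(U)$ has
at least $\dim(U\cap V_i)$ elements larger than $i$. Equality holds for all $i$ if $I$
is chosen greedily, starting from the smallest index. Hence
\[
w_v(U)=c_{1v}\dim U+\sum_{i=1}^{n-1}(c_{i+1,v}-c_{iv})\dim(U\cap V_i).
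\]
As $(U+U')\cap V_i\supseteq (U\cap V_i)+(U'\cap V_i)$, summing over $v$ gives
\begin{equation}\label{super}
w(U)+w(U')\leq w(U\cap U')+w(U+U').
\end{equation}
By \eqref{defT} we have $w(T)\geq 0$, and then $w(U)\leq w(T)$ for every
$U\supseteq T$. So for $\theta\in J$,
\[
\theta\big(\dim T_0-\dim(T_0\cap T)\big)\leq w(T_0)-w(T_0\cap T)
\leq w(T_0+T)-w(T)\leq 0 .
\]
Since $\theta>0$, it follows that $T_0\cap T=T_0$.
\end{proof}

Put $\kappa:=4R^n/\gamma$.

\begin{lemma}\label{le:compare}
For each $q\geq\omega b$ there is a subspace $W=W(q)$ containing $\Sigma(e^q)$ such that
\[
W=T_0\qquad\text{or}\qquad h(W)+h(T_0)\geq q/\kappa .
\]
Moreover, if $h(W)>0$ then $W$ is a gap space for $q$.
\end{lemma}

\begin{proof}
Note that $\gamma q\geq 16b$. Take a reduced basis $\g_1\kdots\g_n$ for $q$. The $n$
points $-\lambda_i$ cut $J$ into at most $n+1$ pieces, so one piece has length at least
$\gamma$. Its midpoint $\theta$ satisfies
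\begin{equation}\label{theta}
\theta\in J,\qquad\theta\leq\delta-\gamma/2,\qquad
|\lambda_i+\theta|\geq\gamma/2\quad(i=1\kdots n).
\end{equation}
Let $k$ be the number of $i$ with $\lambda_i+\theta<0$, and put
$W:=\spn\{\g_1\kdots\g_k\}$. If $h(W)>0$ then $0<k<n$, and $W$ is a gap space.

A vector $\x\notin W$ has a non-zero $\g_i$-coordinate for some $i>k$. Then
$\lambda_i\geq\gamma-\delta$, and Lemma~\ref{le:reduced}\,(ii) with $I=\{i\}$ gives
\[
h_q(\x)\geq(\gamma-\delta)q-b>b-\delta q\geq\tfrac1n\log\DL-\delta q .
\]
Hence $\Sigma(e^q)\subseteq W$.

Suppose that $W\neq T_0$. Then $T_0$ is a complement of $\spn\{\g_i:i\notin I\}$ for some
$I\neq\{1\kdots k\}$. Indeed, we need the coordinate functions with index in $I$ to form
a basis of the dual of $T_0$. If $T_0\not\subseteq W$, we can include an index $i>k$; and
if $T_0\subsetneq W$, then $\#I<k$. By \eqref{theta},
\[
\sum_{i\in I}(\lambda_i+\theta)\geq\sum_{i\leq k}(\lambda_i+\theta)+\gamma/2 .
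\]
Lemma~\ref{le:reduced}\,(ii) gives $h_q(T_0)\geq q\sum_{i\in I}\lambda_i-b$, and
Lemma~\ref{le:basic}\,(ii) gives $h_q(W)\leq q\sum_{i\leq k}\lambda_i+b$. Therefore
\[
\big(h_q(T_0)+q\theta\dim T_0\big)-\big(h_q(W)+q\theta\dim W\big)\geq\gamma q/2-2b .
\]
By Lemma~\ref{le:basic}\,(i) and \eqref{defT0}, the left-hand side is at most
$R^n(h(T_0)+h(W))+2b$. So $R^n(h(T_0)+h(W))\geq\gamma q/2-4b\geq\gamma q/4$.
\end{proof}

\begin{lemma}\label{le:heightT0}
We have $h(T_0)<\omega^{2m}b$.
\end{lemma}

\begin{proof}
Suppose not, and put $q_l:=2\kappa\,\omega^{l-1}h(T_0)$ for $l=1\kdots m$. Under either
alternative of Lemma~\ref{le:compare},
\[
h(W(q_l))\geq h(T_0)\geq\omega^{2m}b\geq\omega^{m+1}b\,q_l/q_1 .
\]
This contradicts Theorem~\ref{th:gap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Put $q_*:=2\kappa\,\omega^{2m}b$, and call $q$ \emph{exceptional} if $q\geq q_*$ and
$\Sigma(e^q)\not\subseteq T_0$. For such $q$ we have $W(q)\neq T_0$, so
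Lemmas~\ref{le:compare} and~\ref{le:heightT0} give $h(W(q))\geq q/(2\kappa)$. If there
were exceptional $q_1\kdots q_m$ with $q_{l+1}\geq\omega q_l$ for all $l$, we would have
\[
h(W(q_l))\geq\frac{q_1}{2\kappa}\cdot\frac{q_l}{q_1}\geq\omega^{2m}b\,q_l/q_1
\qquad(l=1\kdots m),
\]
against Theorem~\ref{th:gap}.

Let $q_0:=\log C_0$, and consider the intervals $[\omega^iq_0,\omega^{i+1}q_0)$ for
$i\geq 0$. By what we have just shown, fewer than $m$ of those with even $i$, and fewer
than $m$ of those with odd $i$, contain an exceptional $q$.

It remains to count the intervals which start below $q_*$. From $q_0\geq\frac12$,
$q_0\geq R^{-1}\log\HL$ and $n\leq R$ we get $b\leq 3R^{n+1}q_0$. Further,
$24/\gamma\leq m$ and $R^{2n+1}\leq e^m$. Hence
\[
q_*\leq 24\gamma^{-1}R^{2n+1}\omega^{2m}q_0\leq me^m\omega^{2m}q_0\leq\omega^{3m}q_0 ,
\]
and at most $3m$ intervals start below $q_*$. So at most $5m$ intervals in all contain a
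$q$ with $\Sigma(e^q)\not\subseteq T_0$. In view of Lemma~\ref{le:inclusion}, this proves
the theorem.
\end{proof}

\noindent
{\bf Remark.} Theorems~\ref{th:int} and~\ref{th:main} thus hold with $T_0$ in place of
$T$. For $\theta\in J$, all subspaces maximizing $w(U)-\theta\dim U$ have the same
dimension, and by \eqref{super} the intersection of two of them is again a maximizer. So
$T_0$ is the only one, and is therefore defined over $K$. By Lemma~\ref{le:heightT0} it
lies in an effectively computable finite set of subspaces.

\begin{thebibliography}{99}

\bibitem{BV} E.~Bombieri, J.D.~Vaaler, \emph{On Siegel's Lemma},
Invent. Math. 73 (1983), 11--32.

\bibitem{BS} E.~Breuillard, N.~de~Saxc\'e, \emph{A subspace theorem for manifolds},
J. Eur. Math. Soc. 26 (2024), 4273--4313.

\bibitem{E95} J.-H.~Evertse, \emph{An explicit version of Faltings' Product Theorem and an
improvement of Roth's lemma}, Acta Arith. 73 (1995), 215--248.

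\bibitem{E96} J.-H.~Evertse, \emph{An improvement of the quantitative Subspace theorem},
Compositio Math. 101 (1996), 225--311.

\bibitem{EF} J.-H.~Evertse, R.G.~Ferretti, \emph{A further improvement of the Quantitative
Subspace Theorem}, Ann. of Math. 177 (2013), 513--590; arXiv:1008.2340.

\bibitem{ES} J.-H.~Evertse, H.P.~Schlickewei, \emph{A quantitative version of the Absolute
Subspace Theorem}, J. reine angew. Math. 548 (2002), 21--127.

\bibitem{FW} G.~Faltings, G.~W\"ustholz, \emph{Diophantine approximations on projective
spaces}, Invent. Math. 116 (1994), 109--138.

\bibitem{H} W.~Hoeffding, \emph{Probability inequalities for sums of bounded random
variables}, J. Amer. Statist. Assoc. 58 (1963), 13--30.

\bibitem{RT} D.~Roy, J.L.~Thunder, \emph{An absolute Siegel's Lemma},
J. reine angew. Math. 476 (1996), 1--26.

\bibitem{Schl} H.P.~Schlickewei, \emph{The $\mathfrak p$-adic Thue--Siegel--Roth--Schmidt
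theorem}, Arch. Math. 29 (1977), 267--270.

\bibitem{S72} W.M.~Schmidt, \emph{Norm form equations}, Ann. of Math. 96 (1972), 526--551.

\bibitem{S80} W.M.~Schmidt, \emph{Diophantine Approximation}, Lecture Notes in Math. 785,
Springer, 1980.

\bibitem{S89} W.M.~Schmidt, \emph{The subspace theorem in diophantine approximations},
Compositio Math. 69 (1989), 121--173.

\bibitem{St} R.~Stephan, \emph{The Evertse--Ferretti interval result for a set of weights,
and the exponent $1/2$ in three complexity bounds}, preprint (2026), arXiv:2611.16536.

\end{thebibliography}

\end{document}
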